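\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hyp}{\mathbb{H}}
\newcommand{\AdS}{\mathrm{AdS}^{3,1}}
\newcommand{\fff}{\mathrm{I}}
\newcommand{\sff}{\mathrm{I\!I}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\ft}{\mathfrak{t}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\title[Anti-de Sitter spacetimes with prescribed topology]{On $(3,1)$-dimensional anti-de Sitter spacetimes with prescribed topology}
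\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $N$ be a finite union of cusped hyperbolic $3$-manifolds whose boundary tori are grouped in pairs. Each choice of gluing maps produces a closed $3$-manifold which carries none of Thurston's geometries. Under two conditions on the pieces, both of which can be read off from their hyperbolic structures, we show that a positive proportion of these manifolds are Cauchy hypersurfaces of globally hyperbolic $(3,1)$-dimensional anti-de Sitter spacetimes. No relation is assumed between the shapes of the cusps that are glued together.

We verify the conditions for pieces with any number of cusps. Consequently, every finite connected graph with at least one edge is the JSJ graph of infinitely many anti-de Sitter Cauchy hypersurfaces with hyperbolic pieces. The fundamental groups of all these manifolds embed discretely in $\mathrm{Sp}(4,\R)$.
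\end{abstract}

\maketitle

\section{Introduction}

\subsection{Main results}
By a $(3,1)$-dimensional \emph{anti-de Sitter spacetime} we mean an oriented, time-oriented Lorentzian $4$-manifold of curvature $-1$. It is \emph{GHMC} whenever it has a closed Cauchy hypersurface and admits no proper extension with the same Cauchy hypersurface. We call a closed, oriented $3$-manifold an \emph{anti-de Sitter slice} whenever it is diffeomorphic to a Cauchy hypersurface of such a spacetime.

One dimension lower, every closed, oriented surface of positive genus is a Cauchy surface, and Mess \cite{Mes} parametrized the corresponding spacetimes. Prosanov--Schlenker--Smith \cite{PSS} have recently shown how they are determined by boundary data. In dimension $(3,1)$ a more basic inverse problem remains open: which closed $3$-manifolds are slices? Every hyperbolic manifold is one. We study the next case in the geometric decomposition, namely manifolds made of hyperbolic pieces glued along tori.

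A \emph{piece} is a connected, oriented, non-compact, complete hyperbolic $3$-manifold $N$ of finite volume, with small cusp neighbourhoods removed. Its boundary consists of flat tori $T_1,\dots,T_k$, which we rescale to have unit area. We call such a torus \emph{rectangular} whenever it contains two orthogonal closed geodesics. We call two of them \emph{mirror} whenever they have finite covers related by an orientation-reversing similarity.

The holonomy of $N$ makes $\R^{3,1}$ into a local system. The restriction to $T_j$ of a class in $H^1(N;\R^{3,1})$ is described by a complex number $b_j$ (Lemma \ref{lem:torus}). Thus $Q_j:=|b_j|^2$ is a quadratic form on $H^1(N;\R^{3,1})$, of rank $1$ or $2$.

\begin{definition}\label{def:piece}
A piece $N$ is
\begin{itemize}
\item \emph{rigid} whenever the restriction $H^1(N;\R^{3,1})\to H^1(\partial N;\R^{3,1})$ is injective;
\item \emph{generic} whenever $Q_j$ has rank $2$ for every rectangular torus $T_j$, and $Q_j$ is not proportional to $Q_l$ for any two distinct mirror tori $T_j$, $T_l$.
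\end{itemize}
\end{definition}

Take finitely many pieces, with repetitions allowed. Fix a pairing $T_j\leftrightarrow T_{j'}$ of all their boundary tori whose graph is connected. A \emph{gluing} is a family $f$ of isotopy classes of orientation-reversing diffeomorphisms $f_j:T_j\to T_{j'}$ with $f_{j'}=f_j^{-1}$. We denote by $M_f$ the closed manifold it defines, and by $|f|$ the largest of the operator norms of the maps $f_j^*:H^1(T_{j'};\R)\to H^1(T_j;\R)$.

\begin{theorem}\label{thm:main}
If every piece is rigid and generic, then
\[
\liminf_{R\to\infty}\ \frac{\#\{f\ |\ |f|\leq R,\ M_f\text{ is an anti-de Sitter slice}\}}{\#\{f\ |\ |f|\leq R\}}>0\ .
\]
\end{theorem}
\noindent We prove Theorem \ref{thm:main} in Section \ref{s:gluing}. Theorem \ref{thm:sector} gives a more precise form: every large gluing is realized, provided that its stretching directions lie in certain intervals.

The hypotheses hold for familiar manifolds.
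\begin{theorem}\label{thm:examples}
\begin{enumerate}
\item Every hyperbolic two-bridge knot or link exterior is rigid.
\item Every piece whose invariant trace field has odd degree is generic.
\item The exteriors of the twist knots $5_2,7_2,9_2,\dots$ are rigid and generic.
\item For every $k\geq1$, the Whitehead link exterior has a $k$-fold cyclic cover with $k+1$ cusps which is rigid and generic.
\end{enumerate}
\end{theorem}
\noindent This is shown in Section \ref{s:examples}. By Mostow rigidity and uniqueness of the JSJ decomposition, only finitely many gluings yield any given manifold. We thus obtain the following result.

\begin{corollary}
Every finite connected graph with at least one edge is the JSJ graph of infinitely many anti-de Sitter slices all of whose JSJ pieces are hyperbolic.
\end{corollary}

Lemma \ref{lem:data} converts Theorem \ref{thm:main} into a statement about linear groups.

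\begin{corollary}\label{cor:sp}
If every piece is rigid and generic then, for a positive proportion of gluings $f$, the group $\pi_1(M_f)$ is isomorphic to a discrete subgroup of $\mathrm{Sp}(4,\R)$.
\end{corollary}

\begin{remark}
These results fall short of a classification of anti-de Sitter slices. We do not compute the proportion in Theorem \ref{thm:main}, we say nothing about the remaining gluings, and we do not know whether either hypothesis can be removed.
\end{remark}

\subsection{Context and related work}
The topology of higher-dimensional GHMC anti-de Sitter spacetimes is among the problems collected in \cite{BBD}. The classical examples are the Fuchsian spacetimes, their deformations, and the split spacetimes (see Barbot--M\'erigot \cite{BM} and Barbot \cite{Bar}). In dimension $(3,1)$, their slices are modelled on $\hyp^3$ or on $\hyp^2\times\R$. In higher dimensions, Lee--Marquis \cite{LM} and Monclair--Schlenker--Tholozan \cite{MST} found slices with hyperbolic fundamental group which are not hyperbolic manifolds. Beyrer--Kassel \cite{BK} developed the deformation theory without any hyperbolicity assumption.

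The work closest to ours concerns convex projective structures. Building on that of Benoist \cite{Ben}, Ballas--Danciger--Lee \cite{BDL} showed, under a cohomological hypothesis, that the cusps of a hyperbolic $3$-manifold can be opened projectively into totally geodesic tori. They deduced that the double is convex projective, treated some other special gluings, and asked about general ones. The idea of opening cusps and then matching peripheral holonomies is theirs. What is new here, besides the anti-de Sitter cusp model, is a way of solving the matching equations for a set of gluings of positive density.

The cohomology group in Definition \ref{def:piece} also governs deformations into $\mathrm{SO}(4,1)$. In that setting it was studied by Johnson--Millson \cite{JM}, Kapovich \cite{Kap}, Scannell \cite{Sca} and Francaviglia--Porti \cite{FP}. Item (1) of Theorem \ref{thm:examples} is due to Kapovich and Scannell, and we include its short proof.

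Finally, Leeb \cite{Lee} showed that every $M_f$ carries a Riemannian metric of non-positive curvature. Thurston asked whether every $3$-manifold group embeds in $\mathrm{GL}(4,\R)$, and Button \cite{But} gave a counterexample among graph manifolds. Corollary \ref{cor:sp} provides a large class of non-geometric manifolds for which the answer is affirmative.

\subsection{Techniques}
When a cusp is opened, its peripheral group acts by two commuting boosts. Their rapidities are classes $\ell^+,\ell^-\in H^1(T;\R)$, and two opened cusps may be glued whenever these classes agree. There are as many equations as unknowns. However, small deformations reach only a thin set of pairs $(\ell^+,\ell^-)$, and there is no evident reason for the sets coming from the two sides to meet.

We work near the edge of the deformation space, where one boost degenerates to a parabolic and the cusp is only \emph{half-open}. We let $\ell^-$ be very small on one side of the torus, and $\ell^+$ very small on the other. A large gluing map stretches each small class to the size of the large class facing it. To leading order, the equations then decouple: each piece need only have its large classes point in prescribed directions.

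It remains to show that these directions fill an open set. This always fails to first order, since rescaling an infinitesimal deformation does not change them. Rather than computing higher-order terms, we use the fact that eigenvalues are algebraic whereas rapidities are their logarithms, and we apply the theorem of Ax \cite{Ax} on Schanuel's conjecture for power series.

\section{Preliminaries}

\subsection{Anti-de Sitter space}
We write $\R^{3,2}=\C\oplus W$ as an orthogonal sum, where $\C$ is the Euclidean plane and $W$ has a basis $(n,n',e_0)$ whose only non-zero products are
\[
\langle n,n'\rangle=1\qquad\text{and}\qquad\langle e_0,e_0\rangle=-1\ .
\]
We denote by $\AdS$ the quadric $\{\langle x,x\rangle=-1\}$, and we set $G:=\mathrm{SO}_0(3,2)$. The Lie algebra $\fg$ of $G$ is spanned by the maps
\[
(a\wedge c)\,x:=\langle a,x\rangle c-\langle c,x\rangle a\ .
\]
Let $V:=e_0^\perp\cong\R^{3,1}$ and $\fh:=\mathfrak{so}(V)$. As modules over $\mathrm{SO}_0(V)$,
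\[
\fg=\fh\oplus(V\wedge e_0)\cong\fh\oplus V\ .
\]
We identify $\hyp^3$ with the component of $\AdS\cap V$ containing the geodesic
\[
w_0(h):=(e^hn-e^{-h}n')/\sqrt2\ ,
\]
and we take $e_0$ to be its future normal.

By \emph{initial data} on a $3$-manifold we mean a pair $(\fff,\sff)$ of symmetric $2$-tensors which are locally the fundamental forms of a spacelike hypersurface of $\AdS$, with respect to the future normal.

\begin{lemma}\label{lem:data}
A closed, connected, oriented $3$-manifold $M$ carrying initial data is an anti-de Sitter slice. The fundamental group of every slice embeds discretely in $\mathrm{Sp}(4,\R)$.
\end{lemma}
\begin{proof}
Let $B$ denote the shape operator. For small $\eta$, the metric
\[
-dt^2+\fff\big((\cos t+\sin t\,B)\cdot,(\cos t+\sin t\,B)\cdot\big)
\]
on $M\times(-\eta,\eta)$ is locally the pull-back of that of $\AdS$ by the normal exponential map. Since $M$ is closed, $M\times\{0\}$ is a Cauchy hypersurface, and we pass to the maximal extension (see \cite{Notes}).

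The developing map of a slice $M$ embeds its universal cover in $\AdS$ as a closed subset (see \cite{Mes,BM}). The holonomy is therefore discrete and faithful. The associated flat $\R^{3,2}$-bundle is the orthogonal sum of $TM$ and the plane bundle framed by the position and normal vectors. Since $M$ is parallelizable, the underlying principal $G$-bundle is trivial. The holonomy thus lifts to the double cover $\mathrm{Sp}(4,\R)$ of $G$.
\end{proof}

\subsection{Cohomology of the cusps}
Until the end of Section \ref{s:slopes}, $N$ is a single piece with $k$ cusps and with holonomy $\rho_0:\pi_1(N)\to\mathrm{SO}_0(V)$. For each $j$ there exist $g_j^0\in\mathrm{SO}_0(V)$ and a Euclidean coordinate $z_j:\tilde T_j\to\C$ such that, on a collar $T_j\times[h_0-1,h_0]$ of $T_j=T_j\times\{h_0\}$, the developing map is
\begin{equation}\label{eq:dev}
g_j^0\exp(z_j\wedge n)\,w_0(h)\ .
\end{equation}
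We orient $\partial N$ so that every $z_j$ preserves orientation. We also write $z_j$ for the period homomorphism $\pi_1(T_j)\to\C$.

We use two consequences of Poincar\'e duality, valid for any local system $\mathcal E$ with an invariant non-degenerate symmetric form. First, $\dim H^1(T_j;\mathcal E)=2\dim H^0(T_j;\mathcal E)$. Second, the image of $H^1(N;\mathcal E)$ in $H^1(\partial N;\mathcal E)$ is Lagrangian for the cup product.

\begin{lemma}\label{lem:torus}
For $b\in\C$, the $V$-valued form $\omega_b:=\exp(z_j\wedge n)(b\,d\bar z_j)$ is closed and equivariant. The map $b\mapsto[\omega_b]$ is an isomorphism from $\C$ to $H^1(T_j;V)$, under which the cup product becomes $2\Im(\bar bb')$.
\end{lemma}
\begin{proof}
Equivariance is clear. For $a,c\in\C$, we have $(a\wedge n)(b\bar c)=\Re(b\bar a\bar c)\,n$. This is symmetric in $a$ and $c$, so that $\omega_b$ is closed. Since $T_j$ has unit area,
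\[
\int_{T_j}\langle\omega_b\wedge\omega_{b'}\rangle=\langle b,-ib'\rangle-\langle-ib,b'\rangle=2\Im(\bar bb')\ .
\]
The map is thus injective. It is surjective because $H^0(T_j;V)=\R n$.
\end{proof}

We denote by $\cL\subseteq\C^k$ the image of $H^1(N;V)$. It is Lagrangian for the standard symplectic form, so that $\C^k=\cL\oplus i\cL$.

\begin{lemma}\label{lem:connecting}
Suppose that $N$ is rigid. For $\mu,b\in\C^k$, let $u(\mu,b)\in H^1(\partial N;\fg)$ be the class whose restriction to $T_j$ is $[(\mu_j\bar z_j)\wedge n]+[\omega_{b_j}\wedge e_0]$. Then the connecting homomorphism defines an isomorphism
\[
\C^k\oplus i\cL\to H^2(N,\partial N;\fg)\ ;\ (\mu,b)\mapsto\partial u(\mu,b)\ .
\]
\end{lemma}
\begin{proof}
By rigidity and duality, $H^2(N,\partial N;V)$ has dimension $k$. The kernel of $\partial$ on $H^1(\partial N;V)$ is $\cL$, which settles the summand $V$.

For the summand $\fh\cong\mathfrak{sl}(2,\C)$, we use Garland's rigidity theorem \cite{Gar} (see also \cite[Chapter 8]{Kap2}): a class in $H^1(N;\fh)$ which vanishes on every cyclic parabolic subgroup is zero. In particular, $H^1(N;\fh)$ injects into $H^1(\partial N;\fh)$, which has real dimension $4k$. Hence $H^2(N,\partial N;\fh)$ has real dimension $2k$, and it suffices to prove injectivity.

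The coboundaries on $\pi_1(T_j)$ with values in $\C\wedge n$ are the maps $(cz_j)\wedge n$ with $c\in\C$. Thus $(\mu_j\bar z_j)\wedge n$ is a coboundary on each cyclic subgroup, but is one on $\pi_1(T_j)$ only if $\mu_j=0$. If $\partial u(\mu,0)=0$, then $u(\mu,0)$ extends to $N$. The extension vanishes by Garland's theorem, and so $\mu=0$.
\end{proof}

\section{Opening the cusps}\label{s:opening}
We now deform $\rho_0$ so that each peripheral group acts by two commuting boosts, and we realize these deformations by initial data having a standard form near the boundary. Throughout this section $N$ is rigid.

\subsection{The model}
For $b\in\C\setminus\{0\}$ and $\kappa\in\R$, define the $\R$-linear map $\Xi_{b,\kappa}:\C\to\fg$ by
\begin{equation}\label{eq:Xi}
\Xi_{b,\kappa}(z):=z\wedge n+(b\bar z)\wedge e_0+\big(\kappa|b|b\bar z-\tfrac12|b|^2z\big)\wedge n'\ .
\end{equation}
Write $b=\beta e^{2i\phi}$ with $\beta>0$, and set $e_1:=e^{i\phi}$ and $e_2:=ie^{i\phi}$. Then
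\begin{equation}\label{eq:Xipq}
\Xi_{b,\kappa}(xe_1+ye_2)=x\,e_1\wedge p+y\,e_2\wedge q\ ,
\end{equation}
where $p$ and $q$ are the first two of the vectors
\begin{align*}
p&:=n+\beta e_0+(\kappa-\tfrac12)\beta^2n'\ ,\\
q&:=n-\beta e_0-(\kappa+\tfrac12)\beta^2n'\ ,\\
v&:=-n-\kappa\beta e_0-\tfrac12\beta^2n'\ .
\end{align*}
These three vectors of $W$ are pairwise orthogonal, and
\begin{equation}\label{eq:norms}
\langle p,p\rangle=-2(1-\kappa)\beta^2\ ,\qquad
\langle q,q\rangle=-2(1+\kappa)\beta^2\ ,\qquad
\langle v,v\rangle=(1-\kappa^2)\beta^2\ .
\end{equation}
In particular, the image of $\Xi_{b,\kappa}$ is abelian. For $|\kappa|<1$, both $e_1\wedge p$ and $e_2\wedge q$ generate boosts. For $\kappa=\pm1$, one of them generates a boost and the other is nilpotent.

\subsection{Deforming the holonomy}
Fix $\kappa^0\in\{\pm1\}^k$, and fix $b^0\in\cL$ with no vanishing coordinate. Such vectors exist, since a Lagrangian subspace of $\C^k$ cannot lie in $\{b_j=0\}$.

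\begin{lemma}\label{lem:deform}
There exist representations $\rho:\pi_1(N)\to G$, elements $g_j\in G$, and vectors $\mu,\hat b\in\C^k$, all depending analytically on $(\delta,b,\kappa)$ near $(0,b^0,\kappa^0)$ in $\R\times\cL\times\R^k$, with the following properties.
\begin{enumerate}
\item For $\delta=0$, we have $\rho=\rho_0$, $g_j=g_j^0$ and $\hat b=b$.
\item For $\delta>0$ and $\gamma\in\pi_1(T_j)$, denoting $\hat z_j:=z_j+\delta\mu_j\bar z_j$,
\[
\rho(\gamma)=g_j\exp\big(\Xi_{\delta\hat b_j,\kappa_j}(\hat z_j(\gamma))\big)g_j^{-1}\ .
\]
\end{enumerate}
\end{lemma}
\begin{proof}
We use a simplicial form of Kuranishi's method (compare \cite{GM}). Triangulate $N$. A \emph{connection} assigns an element $A_e\in G$ to each oriented edge $e$, with reversed edges receiving inverse elements. Choose a flat connection $A^0$ with holonomy $\rho_0$ such that $A^0_e=\exp(z_j(e)\wedge n)$ on $T_j$, where $z_j(e):=\int_edz_j$. We may suppose that $g_j^0$ is its holonomy along a fixed edge path from the base point to $T_j$. Let $(C^*,d)$ denote the complex of $\fg$-valued cochains twisted by $A^0$ and vanishing on $\partial N$. Let $Z^*$ denote its cocycles, and fix a projection $\Pi:C^2\to Z^2$.

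Let $A$ be a connection near $A^0$ which is flat on $\partial N$. The logarithms of its holonomies around triangles form a cochain $F(A)\in C^2$. For each tetrahedron, a product of conjugates of the four face holonomies is trivial. Hence
\[
|dF(A)|\leq C\,|A-A^0|\,|F(A)|\ .
\]
Since $d$ is injective on $\ker\Pi$, it follows that, for $A$ close enough to $A^0$, the equation $\Pi F(A)=0$ implies $F(A)=0$.

Given $\xi\in C^1$, $\mu\in\C^k$ and $b^\perp\in i\cL$, set $\hat b:=b+b^\perp$ and
\[
A_e:=\begin{cases}
\exp\Xi_{\delta\hat b_j,\kappa_j}(\hat z_j(e))&\text{if }e\subseteq T_j\ ,\\
\exp(\delta\xi_e)A_e^0&\text{otherwise.}
\end{cases}
\]
Here we read $|\delta\hat b_j|$ in \eqref{eq:Xi} as $\delta|\hat b_j|$, so that $A$ is analytic across $\delta=0$. This connection is flat on $\partial N$ and equals $A^0$ for $\delta=0$. Thus $\Psi:=\delta^{-1}\Pi F(A)$ is analytic.

At $\delta=0$, $\Psi$ is the coboundary of the first variation of $A$. This variation is $\xi$ on interior edges and represents $u(\mu,\hat b)$ on $\partial N$. Thus $\Psi|_{\delta=0}$ is linear in $(\xi,\mu,b^\perp,b)$, depends on $\xi$ through the term $d\xi$, and has cohomology class $\partial u(\mu,b^\perp)$. Restrict $\xi$ to a complement of $Z^1$. By Lemma \ref{lem:connecting}, the dependence of $\Psi|_{\delta=0}$ on $(\xi,\mu,b^\perp)$ is then an isomorphism onto $Z^2$, and for each $b$ its unique zero has $\mu=b^\perp=0$. The implicit function theorem now solves $\Psi=0$ for $(\xi,\mu,b^\perp)$. We take $\rho$ and $g_j$ to be the holonomies of the resulting flat connection.
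\end{proof}

Denote $E_j:=H^1(T_j;\R)$. Write $\hat b_j=|\hat b_j|e^{2i\phi_j}$ with $\phi_j$ analytic. For $|\kappa_j|\leq1$, we define the \emph{rapidities} $\ell_j^\pm\in E_j$ by
\begin{equation}\label{eq:rapidities}
\begin{aligned}
\ell_j^+&:=\delta|\hat b_j|\sqrt{2(1-\kappa_j)}\,\Re(e^{-i\phi_j}\hat z_j)\ ,\\
\ell_j^-&:=\delta|\hat b_j|\sqrt{2(1+\kappa_j)}\,\Im(e^{-i\phi_j}\hat z_j)\ .
\end{aligned}
\end{equation}
By \eqref{eq:Xipq} and \eqref{eq:norms}, these are the parameters of the two boosts. We also view them as parallel $1$-forms on $T_j$.

\subsection{Spacelike hypersurfaces}
\begin{lemma}\label{lem:hypersurface}
For $(\delta,b,\kappa)$ close enough to $(0,b^0,\kappa^0)$, with $\delta>0$ and $|\kappa_j|<1$ for all $j$, the manifold $N$ carries initial data which, in a collar $T_j\times[0,\eta)$ of each $T_j$, take the form
\begin{equation}\label{eq:collar}
\fff=dr^2+\tfrac12\cosh^2r\,\big((\ell_j^+)^2+(\ell_j^-)^2\big)\ ,\qquad
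\sff=\tfrac12\cosh r\,\big((\ell_j^+)^2-(\ell_j^-)^2\big)\ .
\end{equation}
\end{lemma}
\begin{proof}
Denote $\Xi:=\Xi_{\delta\hat b_j,\kappa_j}$. On $\tilde T_j\times[h_0-1,h_0]$, the map
\begin{equation}\label{eq:newdev}
g_j\exp(\Xi(\hat z_j))\,w_0(h)
\end{equation}
is $\rho$-equivariant, and it converges smoothly on compact sets to \eqref{eq:dev} as $\delta\to0$. Cover the rest of $N$ by finitely many balls away from $\partial N$. Over each ball, extend the hyperbolic developing map $\rho$-equivariantly from one chosen lift. We combine these maps in $\R^{3,2}$ with a partition of unity on $N$, and project radially to $\AdS$. For small $\delta$, the result is a $\rho$-equivariant spacelike immersion of $\tilde N$ which equals \eqref{eq:newdev} near the boundary. We now prolong it.

Let $\hat p$, $\hat q$, $\hat v$ be the normalizations of $p$, $q$, $v$. They form an orthonormal basis of $W$. The region $\Omega\subseteq\AdS\cap W$ where $\langle w,p\rangle$ and $\langle w,q\rangle$ are both negative is parametrized by
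\[
w=\cosh r\,(\cos\theta\,\hat p+\sin\theta\,\hat q)+\sinh r\,\hat v\ ,\qquad r\in\R\ ,\quad0<\theta<\pi/2\ .
\]
For $w\in W$, we have $(e_1\wedge p)w=-\langle p,w\rangle e_1$ and $(e_2\wedge q)w=-\langle q,w\rangle e_2$. The map $g_j\exp(\Xi(\hat z_j))w$ from $\tilde T_j\times\Omega$ to $\AdS$ therefore pulls the metric back to
\begin{equation}\label{eq:modelmetric}
dr^2+\cosh^2r\,\big(-d\theta^2+\cos^2\theta\,(\ell_j^+)^2+\sin^2\theta\,(\ell_j^-)^2\big)\ .
\end{equation}
Every spacelike arc in $\Omega$ thus sweeps out an equivariant spacelike hypersurface.

As $\beta=\delta|\hat b_j|$ tends to $0$, both $p$ and $q$ tend to $n$, uniformly in $\kappa_j$. Hence the arc $w_0([h_0-1,h_0])$ lies in $\Omega$. Along it,
\[
\sinh r=\frac{e^{-h}-\frac12\beta^2e^h}{\beta\sqrt{2(1-\kappa_j^2)}}\ ,
\]
which is large and decreases with $h$. In the coordinate $s:=\arctan\sinh r$, the metric of $\Omega$ is conformal to $ds^2-d\theta^2$. Our arc is therefore the graph of a function $\theta(s)$ with $|\theta'|<1$, over an interval contained in $\{s>\pi/3\}$, and $T_j$ corresponds to the lower end of this interval. Since $|\theta-\pi/4|<\pi/4$, this function extends smoothly down to $s=0$, with values in $(0,\pi/2)$, with $|\theta'|<1$, and with $\theta=\pi/4$ near $s=0$. This attaches a collar to $N$ along $T_j$.

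Finally, at $w=w_0(h)$, the derivative of $\log\tan\theta$ in the future direction $e_0$ is
\[
\frac{\beta}{\langle w,q\rangle}+\frac{\beta}{\langle w,p\rangle}<0\ .
\]
The future normal of $\{\theta=\pi/4\}$ is thus $-\partial_\theta/\cosh r$, and \eqref{eq:collar} follows from \eqref{eq:modelmetric}.
\end{proof}

\section{Half-open cusps}\label{s:slopes}

\subsection{The slope map}
Fix signs $\epsilon_1,\dots,\epsilon_k$, and set $\kappa_j^0:=-\epsilon_j$. In this section we restrict the family of Lemma \ref{lem:deform} to $\kappa=\kappa^0$. Then $\ell_j^{-\epsilon_j}$ vanishes, and we denote the surviving rapidity by $\ell_j:=\ell_j^{\epsilon_j}$. Our aim is the following result.

\begin{theorem}\label{thm:slopes}
Let $N$ be rigid and generic. For every choice of signs, $b^0$ may be chosen so that, for every small neighbourhood $\cB$ of $b^0$ in $\cL$ and almost every small $\delta>0$, the \emph{slope map}
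\[
\cB\to\mathrm P(E_1)\times\dots\times\mathrm P(E_k)\ ;\ b\mapsto\big([\ell_1],\dots,[\ell_k]\big)
\]
has rank $k$ at some point.
\end{theorem}

Denote $E:=\bigoplus_jE_j=H^1(\partial N;\R)$. This space carries a rational structure and a symplectic form. Identifying $c\in\C$ with the class $\Re(\bar cz_j)\in E_j$, the symplectic form becomes the standard one of $\C^k$.

By \eqref{eq:rapidities}, $\ell=\delta\lambda$ for an analytic map $\lambda(\delta,b)\in E$. At $\delta=0$, its $j$'th component is $2|b_j|e^{i\phi_j}$ or $2i|b_j|e^{i\phi_j}$, according to the sign $\epsilon_j$. Thus
\begin{equation}\label{eq:blambda}
b_j=\epsilon_j\frac{\lambda_j^2}{2|\lambda_j|}\qquad\text{at }\delta=0\ .
\end{equation}
The local diffeomorphism $b_j\mapsto\lambda_j$ of the punctured plane defined by \eqref{eq:blambda} is positively homogeneous of degree $1$ and multiplies areas by $2$. In particular, $\lambda(\delta,\cdot)$ is an immersion near $b^0$ for small $\delta$. We obtain two analytic families of $k$-dimensional subspaces of $E$,
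\[
P(\delta,b):=\partial_b\lambda(\delta,b)\cdot\cL\qquad\text{and}\qquad\Lambda(\delta,b):=\bigoplus_j\R\lambda_j(\delta,b)\ ,
\]
and both are Lagrangian at $\delta=0$. We define the \emph{excess} of a subspace $\ft\subseteq E$ at $(\delta,b)$ by
\[
\mathrm{ex}(\ft):=\dim(P\cap\ft)+\dim(\Lambda\cap\ft)-\dim\ft\ .
\]
For fixed $\ft$, the set $\{\mathrm{ex}(\ft)\geq1\}$ is a finite union of zero sets of analytic maps. In a connected domain it is therefore either everything or of measure zero.

\subsection{The first order picture}
\begin{lemma}\label{lem:excess}
The vector $b^0$ may be chosen so that, for every rational subspace $\ft\subseteq E$, we have $\mathrm{ex}(\ft)\leq0$ at $(0,b)$ for almost every $b\in\cL$ near $b^0$.
\end{lemma}
\begin{proof}
\emph{Reduction to a block.} Write $\cL=U\R^k$ with $U$ unitary. For all but finitely many unit complex numbers $\zeta$, the matrix $\zeta U+\bar\zeta\bar U$ is invertible. For such $\zeta$,
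\[
\zeta\cL=\{x+iSx\ |\ x\in\R^k\}\ ,
\]
where $S$ is real and symmetric. Join $j\neq l$ by an edge whenever $S_{jl}\neq0$, and call the components of this graph \emph{blocks}. The spaces $E$, $\cL$, $P(0,b)$ and $\Lambda(0,b)$ all split as direct sums over blocks.

If $\{j\}$ is a block, then $Q_j$ has rank $1$, so that $T_j$ is not rectangular. Changing the sign of $b_j^0$ turns the line $\R\lambda_j$ through a right angle. We choose this sign so that the line is irrational. We impose no other condition on $b^0$.

Order the blocks, and denote the corresponding summands by $E^{(1)},E^{(2)},\dots$. Let $\ft^{(a)}$ be the projection to $E^{(a)}$ of $\ft\cap(E^{(1)}\oplus\dots\oplus E^{(a)})$. These subspaces are rational, their dimensions add up to $\dim\ft$, and $\dim(P\cap\ft)\leq\sum_a\dim(P^{(a)}\cap\ft^{(a)})$. The same holds for $\Lambda$. Hence $\mathrm{ex}(\ft)\leq\sum_a\mathrm{ex}(\ft^{(a)})$, and we may suppose that there is a single block. We assume that $\mathrm{ex}(\ft)\geq1$ at $(0,b)$ for all $b$ near $b^0$, and we seek a contradiction.

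\emph{For almost every $b$, $P\cap\Lambda=\R\lambda$.} By homogeneity of $b_j\mapsto\lambda_j$, it suffices to show that a vector $(t_jb_j)_j$ with $t_j\in\R$ lies in $\cL$ only if all the $t_j$ are equal. Writing $\zeta b=x+iSx$, this condition gives
\[
\sum_lS_{jl}x_jx_l\,(t_l-t_j)=0\qquad\text{for all }j\ .
\]
By Kirchhoff's matrix-tree theorem, the only solutions are constant provided that
\[
\sum_{\tau}\ \prod_{\{j,l\}\in\tau}S_{jl}x_jx_l\neq0\ ,
\]
where $\tau$ ranges over spanning trees. This polynomial in $x$ is non-zero. Indeed, substitute $x_j=X^{2^j}$. The edge weights $2^j+2^l$ are distinct, so that the spanning tree of greatest weight is unique, and it alone contributes to the top power of $X$.

\emph{The image of $\lambda(0,\cdot)$ is open in $\ft$.} Let $\ft^\perp$ denote the symplectic complement of $\ft$. For any Lagrangian $P$,
\[
\dim(P\cap\ft^\perp)=k-\dim\ft+\dim(P\cap\ft)\ .
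\]
Thus $\mathrm{ex}(\ft^\perp)=\mathrm{ex}(\ft)\geq1$, and so both $\ft$ and $\ft^\perp$ meet $P\cap\Lambda$ non-trivially. By the preceding step and continuity, $\lambda(0,b)\in\ft\cap\ft^\perp$ for all $b$ near $b^0$. These vectors fill a $k$-dimensional manifold. Hence $\ft$ is Lagrangian and they fill an open subset of it.

\emph{The contradiction.} If $k=1$, this contradicts our choice of $b^0$. Suppose that $k\geq2$. Every row of $S$ has a non-zero off-diagonal entry, so that each $b_j$ maps $\cL$ onto $\C$. Each $\lambda_j$ thus maps $\ft$ onto $E_j$, and $|\lambda_j|^2$ is an irreducible real quadratic form on $\ft$. Choose a non-trivial relation $\sum_j\Re(c_jb_j)=0$ satisfied by $\cL$. By \eqref{eq:blambda},
\[
\sum_j\epsilon_j\frac{\Re(c_j\lambda_j^2)}{|\lambda_j|}=0
\]
on an open subset of $\ft$, and the numerators do not all vanish identically. Square roots of pairwise non-proportional irreducible polynomials are linearly independent over the field of rational functions. There therefore exist $j\neq l$ for which $|\lambda_j|$ and $|\lambda_l|$ are proportional on $\ft$.

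It follows that $Q_j$ and $Q_l$ are proportional, and that the projection of $\ft$ to $E_j\oplus E_l$ is the graph of a rational similarity. The projection of a Lagrangian to a symplectic summand is coisotropic, so this graph is Lagrangian, and the similarity reverses orientation. Thus $T_j$ and $T_l$ are mirror, contradicting genericity.
\end{proof}

\subsection{Algebraicity}
Let $\exp:E\to H^1(\partial N;\C^*)\cong(\C^*)^{2k}$ denote the coordinatewise exponential.

\begin{lemma}\label{lem:algebraic}
There is an algebraic subset $Z\subseteq(\C^*)^{2k}$ of dimension at most $k$ which contains $\exp\ell(\delta,b)$ for all $\delta>0$ and all $b$.
\end{lemma}
\begin{proof}
Fix an orthonormal basis $(e_1,e_2)$ of $\C$. The elements $X:=e_1\wedge e_0$ and $Y:=e_2\wedge n$ commute, and satisfy $\operatorname{tr}X^2=2$ and $\operatorname{tr}XY=\operatorname{tr}Y^2=0$. Let $Z_0$ be the set of points $\exp\ell$, with $\ell\in E$, for which there exist $m\in E$, elements $a_j\in\mathrm O(3,2)$, and a representation $\rho$ of $\pi_1(N)$ in $G$ such that
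\[
\rho|_{\pi_1(T_j)}=a_j\exp(\ell_jX+m_jY)\,a_j^{-1}\qquad\text{for all }j\ .
\]
By \eqref{eq:Xipq}, \eqref{eq:norms} and Witt's theorem, $Z_0$ contains the points in question. The displayed equations are algebraic in $(\exp\ell,m,a,\rho)$, so that $Z_0$ is semialgebraic.

By semialgebraic choice, we may take $(m,a,\rho)$ to depend smoothly on $\ell$ over some submanifold of $Z_0$ of top dimension. A tangent vector $\dot\ell$ then defines a class in $H^1(N;\fg_\rho)$, whose restriction to $T_j$ is represented by a conjugate of $\dot\ell_jX+\dot m_jY$. The cup product over $\partial N$ of two such classes, taken with the trace form, vanishes. It also equals $2\sum_j\dot\ell_j\cup\dot\ell_j'$. The submanifold is thus isotropic in logarithmic coordinates, and $\dim Z_0\leq k$. We take $Z$ to be the Zariski closure of $Z_0$, whose complex dimension equals $\dim Z_0$.
\end{proof}

We will combine this with the following result.
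\begin{theorem}[Ax \cite{Ax}]\label{thm:ax}
Let $y_1,\dots,y_r\in t\,\C[[t]]$ be linearly independent over $\Q$, where $r\geq1$. Then the field generated by $y_1,\dots,y_r,e^{y_1},\dots,e^{y_r}$ has transcendence degree at least $r+1$ over $\C$.
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:slopes}]
Choose $b^0$ as in Lemma \ref{lem:excess}. For each rational $\ft$, the set $\{\mathrm{ex}(\ft)\geq1\}$ then has measure zero in a ball about $(0,b^0)$. There are countably many such $\ft$. By Fubini's theorem, for almost every small $\delta>0$, almost every $b\in\cB$ satisfies
\begin{equation}\label{eq:noexcess}
\mathrm{ex}(\ft)\leq0\qquad\text{for all rational }\ft\ .
\end{equation}
Fix such a $\delta$, and suppose that the slope map has rank less than $k$ throughout $\cB$.

The points at which $Z$ fails to be smooth of dimension $k$ form an algebraic set of dimension less than $k$. Its preimage under the immersion $\exp\ell(\delta,\cdot)$ has measure zero. We may therefore choose $b$ outside this preimage, satisfying \eqref{eq:noexcess}, and at which the rank of the slope map is maximal. In logarithmic coordinates, the tangent space of $Z$ at $\exp\ell(\delta,b)$ is $P\otimes\C$.

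By the constant rank theorem, there is a regular analytic arc $b(t)$ with $b(0)=b$ along which the slopes are constant. The non-constant arc
\[
y(t):=\ell(\delta,b(t))-\ell(\delta,b)
\]
lies in $\Lambda$. Let $\ft$ be the smallest rational subspace containing it, and let $r:=\dim\ft$. The coordinates $y_1,\dots,y_r$ of $y$ in a basis of the integer lattice of $\ft$ are linearly independent over $\Q$. They generate a field of transcendence degree at most $\dim(\Lambda\cap\ft)$.

The transcendence degree of $\C(e^{y_1},\dots,e^{y_r})$ is the dimension of the Zariski closure of the arc $\exp\ell(\delta,b(t))$. This closure is irreducible, and it lies both in $Z$ and in a coset of the subtorus with Lie algebra $\ft\otimes\C$. Its dimension is at most that of its Zariski tangent space at $\exp\ell(\delta,b)$, and hence at most $\dim(P\cap\ft)$. By Theorem \ref{thm:ax},
\[
r+1\leq\dim(\Lambda\cap\ft)+\dim(P\cap\ft)\ ,
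\]
which contradicts \eqref{eq:noexcess}.
\end{proof}

\section{Gluing}\label{s:gluing}

\subsection{The matching equations}
We return to the setting of Theorem \ref{thm:main}, and we let $j$ range over the boundary tori of all the pieces. For a gluing $f$, denote $A_j:=f_j^*:E_{j'}\to E_j$. Since the tori have unit area, $|\det A_j|=1$. When $\|A_j\|>1$, we denote by $u_j(f)\in\mathrm P(E_j)$ the major axis of the image of the unit circle under $A_j$. Since $A_{j'}=A_j^{-1}$, the line most contracted by $A_j$ is $u_{j'}(f)$.

\begin{theorem}\label{thm:sector}
Suppose that every piece is rigid and generic. There exist non-empty open intervals $J_j\subseteq\mathrm P(E_j)$ and $R_0>1$ with the following property. If $\|A_j\|\geq R_0$ and $u_j(f)\in J_j$ for all $j$, then $M_f$ is an anti-de Sitter slice.
\end{theorem}
\begin{proof}
Choose signs with $\epsilon_{j'}=-\epsilon_j$ for all $j$. For each piece, Theorem \ref{thm:slopes} provides $\delta>0$ and a regular point of the slope map, both within the range of Lemma \ref{lem:hypersurface}. We fix these values of $\delta$. We let $b$ denote the parameters of all the pieces together, and $b^*$ the regular point.

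Write $\kappa_j=-\epsilon_j(1-\nu_j)$. By \eqref{eq:rapidities},
\[
\ell_j^{\epsilon_j}=\ell_j(b,\nu)\qquad\text{and}\qquad\ell_j^{-\epsilon_j}=\sqrt{\nu_j}\;m_j(b,\nu)\ ,
\]
where $\ell_j$ and $m_j$ are analytic near $(b^*,0)$ and form a basis of $E_j$. Denote $\sigma_j:=[\ell_j]$. By the inverse function theorem, $(\sigma,\nu)$ are coordinates near this point. Choose a box
\[
K:=\prod_jI_j\times\prod_j[0,\eta]
\]
in these coordinates, where $I_j$ is a closed interval about $[\ell_j(b^*,0)]$. We take $K$ so small that $[m_j]\notin I_j$ throughout $K$, and that Lemma \ref{lem:hypersurface} applies wherever all the $\nu_j$ are positive. Let $J_j$ be an open interval whose closure lies in the interior of $I_j$.

Given $f$ with $u_j(f)\in J_j$ for all $j$, define $\Phi(\sigma,\nu)=(\tilde\sigma,\tilde\nu)$ on $K$ by
\[
\tilde\sigma_j:=[A_jm_{j'}]\qquad\text{and}\qquad\tilde\nu_{j'}:=\frac{|\ell_j|^2}{|A_jm_{j'}|^2}\ .
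\]
By compactness, the angle between $m_{j'}$ and the contracted line $u_{j'}(f)$ is bounded below, independently of $f$. Hence $|A_jm_{j'}|\geq c\|A_j\|$, and $[A_jm_{j'}]$ lies within $C\|A_j\|^{-2}$ of $u_j(f)$, for uniform constants $c,C>0$. For $R_0$ large, $\Phi$ thus maps $K$ continuously into itself. By Brouwer's theorem it has a fixed point. At this point every $\nu_j$ is positive, and
\[
\ell_j=\pm A_j\big(\sqrt{\nu_{j'}}\,m_{j'}\big)\qquad\text{for all }j\ .
\]
Since $\epsilon_{j'}=-\epsilon_j$, the equations with indices $j$ and $j'$ together say that
\begin{equation}\label{eq:match}
f_j^*(\ell_{j'}^+)^2=(\ell_j^+)^2\qquad\text{and}\qquad f_j^*(\ell_{j'}^-)^2=(\ell_j^-)^2\ .
\end{equation}

Equip each piece with the initial data of Lemma \ref{lem:hypersurface}. Represent each $f_j$ by an affine map, and use $r$ on one side and $-r$ on the other as a coordinate across each torus. The tensors \eqref{eq:collar} are even in $r$, so by \eqref{eq:match} they join to form smooth initial data on $M_f$. We conclude by Lemma \ref{lem:data}.
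\end{proof}

\subsection{Counting}
We use the equidistribution of lattice points in sectors, in the following form (see \cite[Th\'eor\`eme 4.1.1]{Rob}). Let $x,y\in\hyp^2$. Associate to $\gamma\in\mathrm{SL}(2,\Z)$ the direction of $\gamma y$ seen from $x$ and the direction of $\gamma^{-1}x$ seen from $y$. As $t\to\infty$, the pairs arising from those $\gamma$ with $d(x,\gamma y)\leq t$ become equidistributed for the product of the angular measures.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix a pair $\{j,j'\}$ and one possible value $A_j^0$ of $A_j$. The possible values are the maps $\gamma A_j^0$, with $\gamma\in\mathrm{SL}(H^1(T_j;\Z))$. View $\hyp^2$ as the space of unit-area Euclidean structures on $E_j$. Let $x$ be the given structure, and let $y$ be the image under $A_j^0$ of that of $E_{j'}$. Then $d(x,\gamma y)=2\log\|A_j\|$, and the two directions above correspond to $u_j(f)$ and $u_{j'}(f)$.

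Among the maps of norm at most $R$, the proportion with $(u_j,u_{j'})\in J_j\times J_{j'}$ therefore tends to a positive limit. Only finitely many of them have norm less than $R_0$. The gluing maps of distinct pairs are chosen independently, and the result follows from Theorem \ref{thm:sector}.
\end{proof}

\section{Examples}\label{s:examples}
A $V$-valued cocycle defines an affine action of $\pi_1(N)$ on $V$ with linear part $\rho_0$. Its class vanishes on a subgroup exactly when that subgroup has a fixed point. To prove rigidity, we must thus show that $\pi_1(N)$ has a fixed point whenever all of its peripheral subgroups do.

\subsection{Two-bridge links and trace fields}
\begin{proof}[Proof of Theorem \ref{thm:examples}, Items (1)--(3)]
A two-bridge link group is generated by two meridians. Suppose that each has a fixed point. Its fixed set is then an affine plane, because its linear part is parabolic. The directions of these two planes are complementary, since $\rho_0$ fixes no non-zero vector. The planes therefore meet, which proves (1).

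The invariant trace field contains all ratios of periods of each $z_j$ (see \cite{NR}). A rectangular torus yields a purely imaginary such ratio. If $T_j$ and $T_l$ are mirror and $\tau$ is a non-real ratio for $T_j$, then $\bar\tau$ is a ratio for $T_l$, and the field contains $\tau-\bar\tau$. However, a non-zero purely imaginary algebraic number generates a field with an automorphism of order $2$, and so has even degree. In odd degree there are thus no rectangular or mirror tori, which proves (2).

By \cite{HS}, the trace field of the hyperbolic twist knot with $c$ crossings has degree $c-2$. Item (3) therefore follows from (1) and (2).
\end{proof}

\subsection{Covers of the Whitehead link}
Let $K_0\cup K_1$ be the Whitehead link. The exterior of $K_0$ is a solid torus, in which $K_1$ clasps itself. Its $k$-fold cyclic cover is a solid torus containing a closed chain of $k$ rings. We denote by $N_k$ the exterior of this chain in the solid torus, by $T_0$ its outer boundary, and by $T_1,\dots,T_k$ the boundaries of the rings. We will use the theorem of Adams \cite{Ada} that an essential thrice-punctured sphere is isotopic to a totally geodesic one. Item (4) of Theorem \ref{thm:examples} consists of the next two lemmas.

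\begin{lemma}
The piece $N_k$ is rigid.
\end{lemma}
\begin{proof}
Pull-back to a finite cover is injective in cohomology, so we may replace $k$ by $3k$. Each ring then bounds a disc punctured once by each of its two neighbours, and consecutive discs cross along a clasp arc. The manifold $N_k$ retracts onto the union of these punctured discs and $T_1,\dots,T_k$. On each of these tori the discs trace a longitude and two meridians, which cut it into cells. The union of the punctured discs therefore carries all of $\pi_1(N_k)$, and its preimage in the universal cover is connected.

Consider an affine action in which every peripheral subgroup has a fixed point. We represent parabolic points by null vectors $\xi\in V$. The stabilizer of $\xi$ then fixes pointwise an affine line $L_\xi$ parallel to $\xi$.

Let $D$ be a lift of one of the punctured discs. Its stabilizer $\Gamma_D$ is Fuchsian, and its linear part fixes a spacelike vector $\nu$. The cocycle is trivial on the three boundary subgroups of $\Gamma_D$. Its component along $\R\nu$ is a homomorphism vanishing on generators. Its component in $\nu^\perp\cong\mathfrak{sl}(2,\R)$ is a coboundary, because the thrice-punctured sphere has no infinitesimal deformations preserving its cusps. Thus $\Gamma_D$ fixes pointwise an affine line $\Delta$ parallel to $\nu$.

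Let $\xi$ be a parabolic point of $\Gamma_D$. Both $\Delta$ and $L_\xi$ lie in the fixed plane of the corresponding parabolic element, so they meet in a point $o_\xi$. This point depends only on the $\Gamma_D$-orbit of $\xi$.

Now let another lift $D'$ cross $D$ along a clasp arc with ends $\xi$ and $\xi'$, and let $\nu'$ be its normal. The two discs have different boundary slopes at $\xi$, so that $(\xi,\xi',\nu,\nu')$ is a basis of $V$. The difference $L_\xi-L_{\xi'}$ is a well-defined element of $V/\operatorname{span}(\xi,\xi')$. It is represented by $o_\xi-o_{\xi'}\in\R\nu$, and likewise by a multiple of $\nu'$. It therefore vanishes, and $o_\xi=o_{\xi'}$ is the point $L_\xi\cap L_{\xi'}$.

The two clasp arcs of a disc join its outer cusp to each of the other two. Hence all the points $o_\xi$ of $D$ coincide in a single point $o(D)$, and $o(D)=o(D')$ whenever $D$ and $D'$ cross. By connectedness, $o(D)$ is independent of $D$, and so it is fixed by $\pi_1(N_k)$.
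\end{proof}

\begin{lemma}
The piece $N_k$ is generic.
\end{lemma}
\begin{proof}
An embedded totally geodesic surface, with its unit normal as coefficient, is Poincar\'e dual to a \emph{bending class} in $H^1(N_k;V)$ (see \cite{JM}). Consider one of its boundary curves on $T_j$, of length $L$ and direction $e^{i\psi}$. Up to a universal sign, the contribution of this curve to the cup product with $\omega_{b'}$ is
\[
L\,\langle ie^{i\psi},b'e^{-i\psi}\rangle=L\Im(e^{-2i\psi}b')\ .
\]
By Lemma \ref{lem:torus}, it thus contributes $\frac12Le^{2i\psi}$ to $b_j$, up to the same sign.

Each component of the Whitehead link bounds a disc punctured twice by the other. This disc meets one cusp in a longitude and the other in two meridians. On both cusps, the ratio of longitude to meridian is $\pm2+2i$ (see \cite{NR}). The longitude is thus $2\sqrt2$ times as long as the meridian and makes an angle of $\pi/4$ with it, so that their contributions to $b_j$ are orthogonal.

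The disc bounded by $K_0$ has $k$ lifts to $N_k$. The $j$'th of them meets $T_0$ in a longitude and $T_j$ in two meridians, and we give it weight $y_j$. We give weight $w$ to the full preimage of the disc bounded by $K_1$. On the resulting bending classes, up to positive constant factors,
\[
Q_0=8(y_1+\dots+y_k)^2+4k^2w^2\qquad\text{and}\qquad Q_j=4y_j^2+8w^2\quad(1\leq j\leq k)\ .
\]
These forms all have rank $2$, and no two of them are proportional. Hence $N_k$ is generic.
\end{proof}

\end{document}
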